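\documentclass[11pt, a4paper, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vol}{vol}
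\DeclareMathOperator{\res}{res}

\title[Murmurations in higher rank, level aspect]{Murmurations of newforms of large level on $\GL(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be square-free and let $p$ be a prime of size $N$. For every $n \geq 3$, we determine the correlation between root numbers and $p$-th Hecke eigenvalues in the family of Hecke--Maa\ss{} cuspidal newforms of level $N$ on $\PGL(n)$. This is the higher rank counterpart of Zubrilina's murmuration theorem. It is unconditional, uses no harmonic weights, and needs no average over $p$ or $N$. For prime $N$ and varying central character, we obtain a second formula, valid for all $n \geq 2$ with a power saving. The methods involve an operator that computes root numbers and a reciprocity law for Arthur's trace formula.
\end{abstract}

\maketitle

\section{Introduction}

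Fix an integer $n \geq 2$. We study how the root number $\varepsilon(\pi)$ of a cusp form on $\GL(n)$ correlates with its Hecke eigenvalues as the level grows. Let $\cF(N)$ be the set of cuspidal automorphic representations of $\GL_n(\A_\Q)$ of conductor $N$ that are trivial on the positive real scalars and $\mathrm{O}(n)$-spherical at infinity. Let $\cF_0(N)$ be the subset with trivial central character. In classical language, these are the Hecke--Maa\ss{} newforms for $\Gamma_1(N)$ and $\Gamma_0(N)$. For a prime $p \nmid N$, write $\lambda_\pi(p)$ for the sum of the Satake parameters of $\pi_p$.

Both families are infinite, so we fix a spectral cut-off. Let $f$ be a smooth, compactly supported, bi-$\mathrm{O}(n)$-invariant function on $G_\infty^1 = \{ g \in \GL_n(\R) : |\det g| = 1\}$, and put $h(\pi) = \tr \pi_\infty(f)$. Define
\[
S_0(N,p) = \sum_{\pi \in \cF_0(N)} h(\pi)\, \overline{\varepsilon(\pi)} \sqrt{p}\, \lambda_\pi(p), \qquad
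S(N,p) = \sum_{\pi \in \cF(N)} h(\pi)\, \overline{\varepsilon(\pi)} \sqrt{p}\, \lambda_\pi(p).
\]
The \emph{murmuration problem} in the level aspect asks for the behaviour of these sums when $p \asymp N$. Despite the factor $\sqrt p$, they should be only as large as the families themselves, that is, of size about $N^{n-1}$ and $N^n$, and they should oscillate with $p/N$.

\subsection{Some history}

Murmurations were found in numerical data on elliptic curves by He, Lee, Oliver and Pozdnyakov \cite{HLOP}. Sarnak \cite{Sar} formulated the problem for general families of $L$-functions. The first theorem for cusp forms is due to Zubrilina \cite{Zub} (see also \cite{NRWX}), who treats holomorphic newforms of square-free level, on average over the level. Dirichlet characters were treated by Lee, Oliver and Pozdnyakov \cite{LOP}. For $\GL(2)$ there are further results in the weight aspect \cite{BBLL}, the eigenvalue aspect \cite{BLLSZ} and the depth aspect \cite{BKLMY}.

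The only result we know of for $n > 2$ is the recent theorem of Tomczak \cite{Tom} in the depth aspect. There, $n$ is an odd prime, and the representations are supercuspidal of growing conductor at a fixed set of primes. The proof uses the Riemann hypothesis for Dirichlet $L$-functions and Dedekind zeta functions, for which it quotes recent work. The supercuspidal condition removes the continuous spectrum and the non-elliptic conjugacy classes from the trace formula.

At square-free level no local component is supercuspidal, and the ramified primes vary. All terms of the trace formula are then present, and they have to be controlled for a Hecke operator as large as the level.

\subsection{Statement of results}

Throughout, $y = p/N$ lies in a fixed compact interval $I \subset (0, \infty)$ of positive length. Normalise the Haar measure $dg$ on $G^1_\infty$ by $|\det X|^{-n} dX = dg \, dr/r$, where $X = r^{1/n} g$ and $dX$ is Lebesgue measure. Put
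\[
\hat f(\xi) = \int_{G_\infty^1} f(g)\, e(-\xi \tr g) \, dg .
\]
For $n \geq 3$, let $w_\pm$ be the density of the image of $f(g)\,dg$, restricted to $\det g = \pm 1$, under the trace. It is continuous and compactly supported. For $t \in \Z$ and $c \in \Q^\times$, define
\[
\fS(t,c) = \prod_{\ell \,:\, c \in \Z_\ell^\times} s_\ell(t,c), \qquad
s_\ell(t,c) = \lim_{m \to \infty} \frac{\ell^m \, \#\{ g \in \GL_n(\Z/\ell^m) : \tr g = t,\ \det g = c \}}{\# \SL_n(\Z/\ell^m)} .
\]
We shall see that $s_\ell = 1 + O(\ell^{-3/2})$ uniformly. Finally, let $\kappa(N) = \prod_{q \mid N} (1 + q^{-1} + \cdots + q^{-(n-2)})$.

\begin{theorem} \label{thm-trivial}
Let $n \geq 3$. As $N \to \infty$ through square-free integers, we have
\[
S_0(N,p) = \kappa(N) N^{n-1} \bigl( \cM_0(p/N) + o(1) \bigr)
\]
uniformly for primes $p \nmid N$ with $p/N \in I$, where
\[
\cM_0(y) = y^{n/2} \Bigl( y^{-1/n} \sum_{\pm} \sum_{t \in \Z} w_\pm\bigl(t y^{-1/n}\bigr)\, \fS(t, \pm y) - \hat f(0) \Bigr).
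\]
\end{theorem}

For $n = 2$ the sum $S_0(N,p)$ is given by a bounded number of class numbers, which is why an average is needed in \cite{Zub}. The function $\cM_0$ depends on $y$ as a rational number. An average over $p$ gives a continuous function of a real variable, which is the murmuration density in the sense of \cite{Sar}.

\begin{corollary} \label{cor-average}
Let $n \geq 3$ and let $N \to \infty$ through primes. The average of $N^{1-n} S_0(N,p)$ over the primes $p \neq N$ with $p/N \in I$ tends to $|I|^{-1} \int_I \cM_0^{\mathrm{av}}(y)\, dy$. Here $\cM_0^{\mathrm{av}}$ is obtained from $\cM_0$ by replacing $\fS(t, \pm y)$ with
\[
\prod_\ell \Bigl( 1 + \frac{\ell \cdot \one_{\ell \mid t} - 1}{(1-\ell)(1-\ell^2) \cdots (1 - \ell^n)} \Bigr).
\]
\end{corollary}

When the central character varies, the arithmetic factors disappear and we can save a power of the level.

\begin{theorem} \label{thm-all}
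Let $n \geq 2$. For distinct primes $N$ and $p$ with $p/N \in I$, we have
\[
S(N,p) = N^n \Bigl( \cM(p/N) + O\bigl(N^{-\frac{1}{n^2+1} + o(1)}\bigr) \Bigr), \qquad \cM(y) = y^{n/2} \hat f(y^{1/n}).
\]
\end{theorem}

The critical points of the trace on $G^1_\infty$ are $\pm 1$. Stationary phase therefore gives
\[
\cM(y) = c_n f(1)\, y^{\frac{1}{2n}} \cos\bigl( 2 \pi n y^{1/n} + \tfrac{\pi (n-1)}{4} \bigr) + O\bigl(y^{-\frac{1}{2n}}\bigr)
\]
as $y \to \infty$, with $c_n > 0$. To turn the theorems into statements about averages, one divides by $\sum h(\pi)$, which is known from \cite{FL18}. For prime $N$ it is $(2V f(1) + o(1)) N^{n-1}$ for $\cF_0(N)$ and $(V f(1) + o(1)) N^n$ for $\cF(N)$, where $V = \zeta(2) \cdots \zeta(n)$.

\subsection{Methods}

Both theorems come from Arthur's non-invariant trace formula.

\subsubsection{Root numbers}
For $n = 2$, the root number is an Atkin--Lehner eigenvalue. For general $n$ and $q \mid N$, we take the double coset of $\diag(1, \ldots, 1, q^{-1})$ and keep only its elements of integral trace. In Section \ref{sec-root} we show that the resulting operator has trace $\overline{\varepsilon(\pi_q)}$ on newforms and trace zero on oldforms. Weighting the double coset by the Godement--Jacquet kernel $\psi_q(\tr g)$ gives a similar operator for all central characters. The same kernel is used for supercuspidal representations in \cite{Tom}.

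\subsubsection{Reciprocity}
The geometric side of the trace formula only sees matrices with rational trace. A factor $\psi_N(\tr g)$ can therefore be moved to the real place, in the manner of the additive reciprocity behind \cite{BK}. This turns a trace formula of level $N$ into one of level $1$. In the latter the trivial representation dominates, and this proves Theorem \ref{thm-all}.

\subsubsection{Counting by characteristic polynomial}
For Theorem \ref{thm-trivial} we evaluate the geometric side. We truncate at a height polynomial in $N$ and extrapolate in the truncation parameter, as in \cite{FM}. Reducible characteristic polynomials are then handled with lattices. An irreducible polynomial contributes a class number, which we write as a product of local densities in the manner of \cite{Gek, FLN}. As in \cite{Tom}, the sum over the $n-2$ middle coefficients replaces the average over $p$ or $N$. The large sieve and a theorem of Lemke Oliver, Thorner and Zaman \cite{LTZ} allow us to truncate the product unconditionally.

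\subsection*{Notation}
The letters $\ell, p, q$ denote primes. Implied constants may depend on $n$, $f$ and $I$. We write $G = \GL_n$ and $K_\ell = G(\Z_\ell)$, with $\vol K_\ell = 1$. The subgroups $K_0(q)$ and $K_1(q)$ of $K_q$ consist of the matrices with last row congruent to $(0, \ldots, 0, \ast)$ and $(0, \ldots, 0, 1)$ modulo $q$. We extend $f$ to $G(\R)$ so that it is invariant under positive scalars. A tensor product of local functions is completed by $\one_{K_\ell}$ at the omitted primes and restricted to $G(\A)^1$. The character $\psi = \prod \psi_v$ of $\A/\Q$ has $\psi_\infty(x) = e(x) = e^{2\pi i x}$. Local root numbers are taken at $s = 1/2$ with respect to $\psi_v$, so they equal $1$ for spherical representations.

\section{Preliminaries on local densities} \label{sec-prelims}

We identify $\chi(Z) = Z^n - e_1 Z^{n-1} + \cdots + (-1)^n e_n$ with the vector $(e_1, \ldots, e_n)$. If $e_n \neq 0$, we write $\chi^\ast$ for the monic polynomial with the inverse roots.

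\subsection{The characteristic polynomial map}

Let $dX$ be the standard additive measure on $M_n(\Q_v)$. For a test function $\phi$, let $\nu_v(\phi, \cdot)$ be the density of the image of $\phi(X)\, dX$ under the characteristic polynomial map. If $\gamma$ has separable characteristic polynomial $\chi$ and $E_v = \Q_v[\gamma]$, the Weyl integration formula gives
\begin{equation} \label{eq-weyl}
\nu_v(\phi, \chi) = |\disc \chi|_v^{1/2} \int_{E_v^\times \backslash G(\Q_v)} \phi(x^{-1} \gamma x) \, \frac{d^\ast x}{d^\ast z}.
\end{equation}
Here $d^\ast x = |\det X|^{-n} dX$, and $d^\ast z$ is the self-dual measure on $E_v$ divided by $|\mathrm{N} z|_v$. We abbreviate
\[
\nu_\infty(\chi) = \nu_\infty(f, \chi), \qquad \nu_\ell(\chi) = \zeta_\ell(2) \cdots \zeta_\ell(n) \, \nu_\ell(\one_{M_n(\Z_\ell)}, \chi).
\]
On the set $e_n \neq 0$, the function $\nu_\infty$ is continuous where $\disc \chi \neq 0$, and it is locally bounded by a theorem of Harish-Chandra \cite{HC}.

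\begin{lemma} \label{lemma-density}
The function $\nu_\ell$ is continuous on $\Z_\ell^n$. It satisfies $\nu_\ell = 1 + O(1/\ell)$ and $\nu_\ell \geq 1 - 1/\ell$. If $\Z_\ell[Z]/(\chi)$ is the maximal order of $E_\ell$, then $\nu_\ell(\chi) = \zeta_{E_\ell}(1)/\zeta_\ell(1)$.
\end{lemma}

\begin{proof}
The characteristic polynomial map is flat, and its fibres are reduced with rational singularities \cite{Kos, Hes}. For such maps, the image of a smooth compactly supported measure has continuous density \cite{AA}. Moreover, for large $\ell$, the normalised number of points of a fibre modulo $\ell^m$ differs from that modulo $\ell$ by $O(1/\ell)$, uniformly in $m$ and in the fibre \cite[Theorem A]{CGH}. Each fibre has $\ell^{n^2-n}(1 + O(1/\ell))$ points over $\F_\ell$ by \cite{Rei}. Hence $\nu_\ell = 1 + O(1/\ell)$.

Let $\chi$ be separable and $R = \Z_\ell[\gamma]$. The integral in \eqref{eq-weyl} is a sum over the $E_\ell^\times$-orbits of $R$-lattices. The free lattices contribute
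\[
|\disc \chi|_\ell^{1/2} \, \vol(R^\times)^{-1} \prod_{j=1}^n \zeta_\ell(j)^{-1}
\]
to the right-hand side. Since $\vol(R^\times) \leq \vol(R) = |\disc \chi|_\ell^{1/2}$, the lower bound follows. If $R$ is maximal, there are no other lattices and $\vol(R^\times) = \vol(R)/\zeta_{E_\ell}(1)$.
\end{proof}

\subsection{Prescribing the trace and the determinant}

\begin{lemma} \label{lemma-types}
Let $n \geq 3$, $t \in \F_\ell$ and $c \in \F_\ell^\times$, and let $\mathcal{C}$ be a conjugacy class of the symmetric group $S_n$. Among the monic polynomials over $\F_\ell$ with $e_1 = t$ and $e_n = c$, a proportion $O(1/\ell)$ is not square-free, and a proportion $|\mathcal{C}|/n! + O(\ell^{-1/2})$ is square-free with factorisation type $\mathcal{C}$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is odd. Consider the variety $x_1 + \cdots + x_n = t$, $x_1 \cdots x_n = c$. After eliminating $x_n$, it is the hypersurface
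\[
P x_{n-1}^2 - P (t - s) x_{n-1} + c = 0, \qquad P = x_1 \cdots x_{n-2}, \quad s = x_1 + \cdots + x_{n-2}.
\]
This quadratic in $x_{n-1}$ is primitive, and $x_1$ divides its discriminant $P(P(t-s)^2 - 4c)$ exactly once. The variety is therefore geometrically irreducible of dimension $n - 2 \geq 1$. It lies in no hyperplane $x_i = x_j$, since by symmetry it would then lie in all of them and be finite. This proves the first claim.

Let $B$ be the \'etale $\F_\ell$-algebra of type $\mathcal{C}$. Its elements of trace $t$ and norm $c$ are the points of a twist of our variety, so there are $\ell^{n-2}(1 + O(\ell^{-1/2}))$ of them by the Lang--Weil bound. All but $O(\ell^{n-3})$ have square-free characteristic polynomial. Each square-free polynomial of type $\mathcal{C}$ arises from $|\operatorname{Aut} B| = n!/|\mathcal{C}|$ elements.
\end{proof}

If $\chi$ is square-free modulo $\ell$ and has $r$ roots in $\F_\ell$, then $\nu_\ell(\chi) = 1 + (r-1)/\ell + O(\ell^{-2})$. A permutation has one fixed point on average, so the two lemmas give
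\begin{equation} \label{eq-s-ell}
s_\ell(t,c) = \int_{\Z_\ell^{n-2}} \nu_\ell(t, e, c) \, de = 1 + O(\ell^{-3/2}), \qquad e = (e_2, \ldots, e_{n-1}).
\end{equation}
The first paragraph of the last proof also applies over $\mathbb{C}$. Thus $\disc(t, e, c)$ never vanishes identically in $e$ when $c \neq 0$. By dominated convergence, $\int \nu_\infty(t,e,c)\,de$ is continuous in $(t,c)$. Since $dX = r^{n-1} dr\, dg$, we obtain the continuity of $w_\pm$ and the formula
\begin{equation} \label{eq-s-infty}
\int_{\R^{n-2}} \nu_\infty(t, e, \pm y) \, de = y^{n - 1 - 1/n} \, w_\pm(t y^{-1/n}).
\end{equation}

\subsection{Class numbers}

Let $n \geq 2$. Put $\cS_p = K_p \diag(p, 1, \ldots, 1) K_p$ and $\cT_q = \cS_q^{-1}$. For square-free $N$ and $p \nmid N$, define
\[
\Phi = f \otimes \one_{\cS_p} \otimes \bigotimes_{q \mid N} \one_{\cT_q}.
\]
All minors of a matrix in $\cT_q$ lie in $q^{-1} \Z_q$. Hence, if $\gamma \in G(\Q)$ has a conjugate in the support of $\Phi$, its characteristic polynomial $\chi_\gamma$ satisfies
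\[
e_j \in N^{-1} \Z, \qquad e_j \ll 1, \qquad e_n = \pm y.
\]
We call such polynomials \emph{admissible}. For an admissible $\chi$, put $g_\ell(\chi) = \nu_\ell(\chi)$ if $\ell \nmid N$ and $g_\ell(\chi) = \nu_\ell(\chi^\ast)$ if $\ell \mid N$.

\begin{lemma} \label{lemma-class-number}
If $\chi$ is admissible and irreducible, then
\[
H(\chi) := \int_{G(\Q) \backslash G(\A)^1} \sum_{\chi_\gamma = \chi} \Phi(x^{-1} \gamma x) \, dx = N^{n-1} \nu_\infty(\chi) \prod_\ell g_\ell(\chi),
\]
where the primes are taken in increasing order. Moreover, $\prod_\ell g_\ell(\chi) \leq N^{o(1)}$.
\end{lemma}

\begin{proof}
Let $E = \Q[Z]/(\chi)$. The matrices $\gamma$ form one conjugacy class, so $H(\chi)$ is $\vol(E^\times \backslash \A_E^1)$ times an adelic orbital integral. For the measure $d^\ast z_\infty \prod \zeta_{E_\ell}(1) d^\ast z_\ell$, this volume is $\res_{s=1} \zeta_E(s)$. By \eqref{eq-weyl} and the product formula for $\disc \chi$,
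\[
H(\chi) = \res_{s=1} \zeta_E(s) \cdot \nu_\infty(\chi) \prod_\ell \frac{\zeta_\ell(1) \cdots \zeta_\ell(n)}{\zeta_{E_\ell}(1)} \, \nu_\ell(\Phi_\ell, \chi).
\]
For $\ell \nmid N$, the functions $\Phi_\ell$ and $\one_{M_n(\Z_\ell)}$ agree on the orbit of $\gamma$. For $q \mid N$ we invert. The maps $X \mapsto X^{-1}$ and $\chi \mapsto \chi^\ast$ have Jacobians $|e_n|^{-2n}$ and $|e_n|^{-n-1}$, and $|e_n|_q = q$. Therefore
\begin{equation} \label{eq-invert}
\zeta_q(2) \cdots \zeta_q(n) \, \nu_q(\one_{\cT_q}, \chi) = q^{n-1} \nu_q(\chi^\ast).
\end{equation}
The formula follows, because $\res_{s=1} \zeta_E(s) = \prod_\ell \zeta_{E_\ell}(1)/\zeta_\ell(1)$ by the prime ideal theorem.

The residue is $O((\log N)^{n-1})$. By Lemma \ref{lemma-density}, $g_\ell$ equals $\zeta_{E_\ell}(1)/\zeta_\ell(1)$ unless $\ell$ divides the non-zero integer $N \disc(N\chi) = N^{O(1)}$. At the remaining primes their ratio is $1 + O(1/\ell)$. This gives the upper bound.
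\end{proof}

\section{Higher rank root number operators} \label{sec-root}

Fix a prime $q$, and write $K = K_q$, $\cT = \cT_q$ and $\cT^0 = \{ g \in \cT : \tr g \in \Z_q\}$. For every $n \geq 1$, define functions on $G(\Q_q)$ by
\[
U_q = q^{-(n-2)/2} \, \one_{\cT^0}, \qquad W_q(g) = (q-1) q^{-n/2} \, \one_{\cT}(g) \, \psi_q(\tr g).
\]
Both are invariant under conjugation by $K$.

\subsection{The double coset}

Let $a = \diag(1, \ldots, 1, q^{-1})$. We have $K \cap a^{-1} K a = K_0(q)$. Thus $\cT$ is the disjoint union of $[K : K_0(q)] = (q^n-1)/(q-1)$ conjugates of $Ka$ under $K$. On this coset,
\[
\tr (ka) = k_{11} + \cdots + k_{n-1,n-1} + k_{nn}/q.
\]
The last row of $k$ is equidistributed among the non-zero vectors modulo $q$. It follows that
\begin{equation} \label{eq-volumes}
\vol \cT^0 = \frac{q^{n-1} - 1}{q-1}, \qquad \int_{\cT} \psi_q(\tr g) \, dg = - \frac{1}{q-1}.
\end{equation}

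Put $U_q^\flat = [K : K_0(q)] \, U_q \one_{Ka}$ and define $W_q^\flat$ in the same way. The functions $U_q$ and $W_q$ are the averages of the $K$-conjugates of $U_q^\flat$ and $W_q^\flat$. Multiplying $ka$ on either side by $k' \in K_0(q)$ multiplies $k_{nn}$ by $k'_{nn}$ modulo $q$. Hence $U_q^\flat$ is bi-$K_0(q)$-invariant and $W_q^\flat$ is bi-$K_1(q)$-invariant. We also note that
\begin{equation} \label{eq-L1}
\| U_q^\flat \|_1 \leq 2 q^{(n-2)/2}, \qquad \| W_q^\flat \|_1 \leq q^{n/2}.
\end{equation}

\begin{lemma} \label{lemma-uniform}
For $n \geq 2$, the pair $(\tr g, \det g)$ with $g \in \cT^0$ is uniformly distributed in $\Z_q \times q^{-1} \Z_q^\times$.
\end{lemma}

\begin{proof}
It suffices to consider $g = ka$ with $k_{nn} = qz$. We use $z \in \Z_q$ and the other entries of $k$ as coordinates. Translating $z$ translates $\tr g$ and fixes $\det k$ modulo $q$. Scaling the first row of $k$ scales $\det k$. Hence the reduction of the map $(\tr g, \det k)$ modulo $q$ is a submersion and takes all values in $\F_q \times \F_q^\times$ equally often. Now apply Hensel's lemma.
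\end{proof}

\subsection{Traces}

Let $\sigma_1 \times \cdots \times \sigma_r$ denote normalised induction from $\GL_{n_1} \times \cdots \times \GL_{n_r}$. The standard parabolic subgroup has $r$ orbits on the non-zero vectors in $\F_q^n$. Mackey's formula therefore gives
\begin{equation} \label{eq-mackey}
(\sigma_1 \times \cdots \times \sigma_r)^{K_\ast(q)} \cong \bigoplus_{j} \Bigl( \sigma_j^{K_\ast(q)} \otimes \bigotimes_{i \neq j} \sigma_i^{K} \Bigr), \qquad \ast \in \{0, 1\}.
\end{equation}
By the Satake isomorphism, the constant term of $\one_\cT$ along this parabolic subgroup is
\begin{equation} \label{eq-satake}
(m_1, \ldots, m_r) \longmapsto \sum_j q^{(n - n_j)/2} \, \one_{\cT}(m_j) \prod_{i \neq j} \one_K(m_i),
\end{equation}
and likewise for $\cS_q$.

\begin{proposition} \label{prop-root}
Let $\phi$ be $U_q$ or $W_q$. For admissible representations $\sigma_j$ of finite length,
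\begin{equation} \label{eq-descent}
\tr (\sigma_1 \times \cdots \times \sigma_r)(\phi) = \sum_j \tr \sigma_j(\phi) \prod_{i \neq j} \dim \sigma_i^K.
\end{equation}
Let $\pi$ be irreducible and generic, with central character $\omega$. If $\pi$ is unramified, then $\tr \pi(U_q) = 0$. If $\pi$ has conductor $q$, then
\[
\tr \pi(W_q) = \omega(-1) \varepsilon(\pi)^{-1}, \qquad
\tr \pi(U_q) = \begin{cases} \varepsilon(\pi)^{-1}, & \omega \text{ unramified}; \\ 0, & \text{otherwise}. \end{cases}
\]
\end{proposition}

\begin{proof}
The trace of $\phi$ on an induced representation is the trace of its constant term on the inducing one \cite{vD}. The trace of a block triangular matrix depends only on the diagonal blocks. On the support of the $j$-th term of \eqref{eq-satake}, it is congruent to $\tr m_j$ modulo $\Z_q$. The factor $q^{(n-n_j)/2}$ converts the normalisation in degree $n$ into that in degree $n_j$. This proves \eqref{eq-descent}.

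Let $n = 1$. Then $U_q = 0$, and for a character $\mu$ of conductor dividing $q$ we have
\[
\mu(W_q) = q^{-1/2} \mu(q)^{-1} \sum_{u \in \F_q^\times} \mu(u) \psi_q(u/q).
\]
This is $-q^{-1/2} \mu(q)^{-1}$ if $\mu$ is unramified, and $\varepsilon(\mu^{-1}) = \mu(-1) \varepsilon(\mu)^{-1}$ otherwise.

Let $n = 2$ and let $\mu$ be unramified. In the Grothendieck group, the twisted Steinberg representation $\mu \mathrm{St}$ is the difference of $\mu |\cdot|^{1/2} \times \mu |\cdot|^{-1/2}$ and $\mu \circ \det$. By \eqref{eq-descent} and \eqref{eq-volumes}, the traces of $U_q$ on these two representations are $0$ and $\mu(q)^{-1}$. The traces of $W_q$ are $-(1 + q^{-1}) \mu(q)^{-1}$ and $-q^{-1} \mu(q)^{-1}$. Both operators thus have trace $-\mu(q)^{-1} = \varepsilon(\mu \mathrm{St})^{-1}$ on $\mu \mathrm{St}$.

A generic $\pi$ is irreducibly induced from essentially square-integrable representations. Conductors and root numbers are multiplicative under such induction. If $\pi$ is unramified, all factors are unramified characters. If it has conductor $q$, one factor is a character of conductor $q$ or some $\mu \mathrm{St}$ as above, and the others are unramified characters. The claims now follow from \eqref{eq-descent}.
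\end{proof}

\section{The trace formula} \label{sec-trace}

\subsection{A reciprocity law}

For $F \in C_c^\infty(G(\A)^1)$ and a standard parabolic subgroup $P = MU$, put
\[
k_P(F, x) = \sum_{\gamma \in M(\Q)} \int_{U(\A)} F(x^{-1} \gamma u x) \, du.
\]
Arthur's distribution $J^T(F)$ is the integral of an alternating sum of truncations of these kernels \cite[\S\S 6, 9]{Art}. It is a polynomial in $T$ of degree at most $n-1$. It does not change if $F$ is conjugated by an element of $G(\hat\Z)$. The trace formula computes $J(F) = J^0(F)$.

Write $\psi_N = \prod_{q \mid N} \psi_q$. For $d \in \Z$, let $\Phi^{(d)}$ be the function $\Phi$ with $f$ replaced by
\[
f_d(g) = f(g)\, e(-d y^{1/n} \tr g), \qquad g \in G^1_\infty.
\]
Note that $\Phi^{(d)}$ is bi-$G(\hat\Z)$-invariant.

\begin{lemma} \label{lemma-reciprocity}
The functions $\Phi(g) \psi_N(d \tr g)$ and $\Phi^{(d)}(g)$ have the same kernel $k_P$ for every $P$. In particular, $J^T$ takes the same value on both.
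\end{lemma}

\begin{proof}
On the support of $\Phi$ in $G(\A)^1$, we have $|\det g_\infty| = y$ and $\tr g_\ell \in \Z_\ell$ for $\ell \nmid N$. The first function is therefore $\psi(d \tr g)$ times the second. For $g = x^{-1} \gamma u x$ as above, $\tr g = \tr \gamma$ is rational, so $\psi(d \tr g) = 1$.
\end{proof}

\subsection{The spectral expansion}

We recall the results of Finis, Lapid and M\"uller. For a standard Levi subgroup $M = \GL_{n_1} \times \cdots \times \GL_{n_r}$, let $\sigma = \sigma_1 \otimes \cdots \otimes \sigma_r$ run over the discrete spectrum of $M(\A)^1$. Let $\mathcal{I}(\sigma, \lambda)$ be the representations unitarily induced from its twists, and let $\Lambda(\sigma)$ be $1$ plus the absolute value of the Casimir eigenvalue of $\sigma_\infty$. By \cite[Corollary 1]{FLM11}, $J(F)$ is a finite linear combination, with coefficients depending only on $n$, of expressions
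\[
\sum_\sigma \int \tr \bigl( \Delta(\sigma, \lambda) \, \mathcal{I}(\sigma, \lambda, F) \bigr) \, d\lambda .
\]
Here $\lambda$ runs over a real vector space of unitary parameters, and $\Delta(\sigma, \lambda)$ commutes with the maximal compact subgroup. The term $M = G$ is the trace of $F$ on the discrete spectrum. There is a constant $k$ such that the following hold.
\begin{enumerate}
\item[(S1)] With the trace norm in place of the trace, each expression is bounded by a fixed $L^1$-Sobolev norm of $F$, provided $F$ is bi-$G(\hat\Z)$-invariant \cite[Theorem 3]{FLM11}.
\item[(S2)] On vectors fixed by $\mathrm{O}(n)$ and by the principal congruence subgroup of level $N$, the operator norm satisfies $\int \| \Delta(\sigma, \lambda) \| (1 + \|\lambda\|)^{-k} d\lambda \ll \Lambda(\sigma)^k N^{o(1)}$ \cite[\S 5 and the proof of Lemma 7.2]{FLM15}.
\item[(S3)] For open subgroups $K' \subset M(\hat\Z)$, we have $\sum_\sigma \Lambda(\sigma)^{-k} \dim \sigma_{\mathrm{fin}}^{K'} \ll [M(\hat\Z) : K']$, where the sum is over $\sigma$ spherical at infinity. This is the polynomial boundedness proved in \cite[\S 4]{FL18}.
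\end{enumerate}
The hypotheses (TWN) and (BD) of the last two references hold for $\GL(n)$ by \cite[Proposition 5.5, Theorem 5.15]{FLM15}.

Let $T_p = p^{-(n-1)/2} \one_{\cS_p}$, which acts on a spherical vector by the sum of the Satake parameters. Put $\theta = \frac12 - \frac{1}{n^2+1}$. The Satake parameters of a cuspidal $\sigma_j$ have absolute value at most $p^\theta$ \cite{LRS}. By \cite{MW}, a non-cuspidal $\sigma_j$ is a quotient of
\[
\rho |\cdot|^{(m-1)/2} \times \cdots \times \rho |\cdot|^{-(m-1)/2}
\]
with $m \geq 2$ and $\rho$ cuspidal. Its parameters are thus at most $p^{(n_j-1)/2}$. If $\rho$ is not a character, then $n_j \geq 2m$ and they are at most $p^{m/2} \leq p^{(n_j-2)/2}$. Let $b$ be the largest degree of a non-cuspidal $\sigma_j$, and put $b = 1$ if there is none. The eigenvalue of $T_p$ on $\mathcal{I}(\sigma, \lambda)$ is then
\begin{equation} \label{eq-hecke}
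\ll p^{\max(\theta, (b-1)/2)}, \quad \text{and it is} \ll p^{\max(\theta, (n-2)/2)} \text{ unless $M = G$ and $\sigma$ is a character.}
\end{equation}
By \eqref{eq-mackey}, a non-cuspidal $\sigma_j$ with a $K_1(q)$-fixed vector is unramified at $q$.

\begin{proposition} \label{prop-spectral}
Let $U_N = \bigotimes_{q \mid N} U_q$. For $n \geq 3$ and square-free $N$,
\[
\sqrt p \, J(f \otimes T_p \otimes U_N) = S_0(N,p) + \kappa(N) N^{n-1} y^{n/2} \hat f(0) + O\bigl(N^{n - 3/2 + \theta + o(1)}\bigr).
\]
For $n \geq 2$ and prime $N$,
\[
\sqrt p \, J(f \otimes T_p \otimes W_N) = S(N,p) + O\bigl(N^{n - 1/2 + \theta + o(1)}\bigr).
\]
\end{proposition}

\begin{proof}
We replace $U_q$ and $W_N$ by $U_q^\flat$ and $W_N^\flat$. This changes neither $J$ nor any trace. The function $f$ acts on the spherical vector of $\mathcal{I}(\sigma, \lambda)$ by a scalar that decays faster than any power of $\Lambda(\sigma) + \|\lambda\|$.

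Consider the first formula. Only representations with a $K_0(N)$-fixed vector contribute. Their central character is unramified everywhere, hence trivial. By Proposition \ref{prop-root}, the cuspidal spectrum of $G$ contributes exactly $p^{-1/2} S_0(N,p)$ to $J$. The only character of $G$ that occurs is the trivial one. By \eqref{eq-volumes}, it contributes
\[
\hat f(0) \, p^{(n-1)/2} (1 + O(1/p)) \cdot \kappa(N) N^{(n-2)/2}.
\]
The other residual representations of $G$ that occur have level $1$. They contribute at most $N^{n-2+o(1)}$, by \eqref{eq-L1}, \eqref{eq-hecke} and (S3).

Now let $M \neq G$. By \eqref{eq-mackey}, each $\sigma$ that occurs determines a factorisation $N = N_0 N_1 \cdots N_r$, where $\sigma_j$ has conductor $N_j$ and a $K_0(N_j)$-fixed vector. There are $N^{o(1)}$ such factorisations. If $j \geq 1$ and $N_j > 1$, then $\sigma_j$ is cuspidal and $n_j \leq n - b$.

At a prime $q \mid N_0$, the space of $K_0(q)$-fixed vectors has dimension at most $n$, and we bound the action of $U_q^\flat$ by \eqref{eq-L1}. At a prime $q \mid N_j$ with $j \geq 1$, this space is a line, by \eqref{eq-mackey} and the uniqueness of new vectors \cite{JPSS}. There $U_q^\flat$ acts by its trace, which has absolute value $1$ by Proposition \ref{prop-root}. By (S2), (S3) and \eqref{eq-hecke}, the $\sigma$ with a given factorisation and a given $b$ contribute at most
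\[
N^{o(1)} \, p^{\max(\theta, \frac{b-1}{2})} \, N_0^{\frac{n-2}{2}} \prod_{j \geq 1} N_j^{n_j - 1} \leq N^{\max(\theta, \frac{b-1}{2}) + \max(\frac{n-2}{2},\, n - b - 1) + o(1)}.
\]
The exponent is $n - 2 + \theta + o(1)$ for $b = 1$ and at most $n - 2 + o(1)$ for $2 \leq b \leq n-1$. Multiplying by $\sqrt p$ proves the first formula.

For the second formula we use $K_1(N)$. The central character $\omega$ of $\pi \in \cF(N)$ is trivial on $-1$ at all places other than $N$, so $\omega_N(-1) = 1$. Hence $\cF(N)$ contributes $p^{-1/2} S(N,p)$. The trivial representation contributes $O(1)$ by \eqref{eq-volumes}. All other $\sigma$ of level $1$, for any $M$, contribute at most $N^{n/2 + \max(\theta, (n-2)/2) + o(1)}$, by \eqref{eq-L1} and \eqref{eq-hecke}.

In the remaining terms, $M \neq G$ and exactly one $\sigma_j$ is ramified. It is cuspidal of conductor $N$, and $n_j \leq n - b$. As before, $W_N^\flat$ acts on a line by a scalar of absolute value $1$. The index in (S3) is less than $N^{n_j}$, so these terms contribute at most $N^{n - b + \max(\theta, (b-1)/2) + o(1)}$. All these bounds are $O(N^{n-1+\theta+o(1)})$.
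\end{proof}

\section{Reduction to the elliptic terms} \label{sec-reduction}

In this section and the next, $n \geq 3$ and $N$ is square-free and large. Let $\Phi_0$ be the function $\Phi$ with $\cT_q^0$ in place of $\cT_q$. Then
\begin{equation} \label{eq-phi0}
\Phi_0 = p^{(n-1)/2} N^{(n-2)/2} \, f \otimes T_p \otimes U_N = \frac1N \sum_{d=1}^N \Phi \cdot \psi_N(d \tr).
\end{equation}
The kernel $k_G(\Phi_0, x)$ is the sum of $\Phi(x^{-1} \gamma x)$ over the $\gamma \in G(\Q)$ with $\tr \gamma \in \Z$.

\begin{proposition} \label{prop-elliptic}
We have $J(\Phi_0) = \sum_\chi H(\chi) + O(N^{2n-4+o(1)})$, where $\chi$ runs over the irreducible admissible polynomials with $e_1 \in \Z$.
\end{proposition}

\subsection{Lattices and truncation}

To $x \in G(\A)$ we attach the lattice of row vectors $L_x = \Q^n \cap \hat\Z^n x_{\mathrm{fin}}^{-1}$ with the norm $\| v x_\infty \|$. It has covolume $|\det x|_\A$. Write $\lambda_1 \leq \cdots \leq \lambda_n$ for its successive minima. If $\Phi(x^{-1} \gamma x) \neq 0$, then $N \gamma$ is an endomorphism of $L_x$ of operator norm $O(N)$.

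Let $J^\tau$ denote $J^T$ at the point where all simple roots take the value $\tau$, and let $\Omega_\tau \subset G(\Q) \backslash G(\A)^1$ be Arthur's truncated Siegel domain for this point. By reduction theory, there are $c_1, c_2 > 0$ such that
\[
\{ \lambda_n / \lambda_1 \leq e^{c_1 \tau} \} \subset \Omega_\tau \subset \{ \lambda_n / \lambda_1 \leq e^{c_2 \tau} \}
\]
for large $\tau$. By \cite[Theorem 7.1]{FL16}, for each open compact subgroup $K'$ there is an $L^1$-Sobolev norm $\mathcal{N}$ such that
\begin{equation} \label{eq-truncation}
\Bigl| J^\tau(F) - \int_{\Omega_\tau} k_G(F, x) \, dx \Bigr| \leq \mathcal{N}(F) \, e^{-\tau/2}
\end{equation}
for all bi-$K'$-invariant $F$ and all $\tau$ larger than a constant independent of $F$.

\subsection{Reducible polynomials}

\begin{lemma} \label{lemma-reducible}
For $\tau \asymp \log N$, the $\gamma$ with reducible characteristic polynomial contribute $O(N^{2n-4+o(1)})$ to $\int_{\Omega_\tau} k_G(\Phi_0, x)\, dx$.
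\end{lemma}

\begin{proof}
Replacing $f$ by a majorant, we may assume that $f \geq 0$. Let $\chi$ be admissible and reducible, with $e_1 \in \Z$. Its roots are $\asymp 1$ in absolute value. The polynomial $N \chi \in \Z[Z]$ is primitive with constant term $\pm p$. Exactly one of its irreducible factors has constant term $\pm p$. The others have constant term $\pm 1$, so their coefficients are bounded.

Thus $\chi = \chi_0 \chi_1$ with coprime monic factors, where $\chi_0$ is irreducible of degree $k$, and $\chi_1$ has degree $j = n - k \geq 1$ and lies in a fixed finite set. The trace coefficient of $\chi_0$ then lies in a fixed finite set too. Since $p$ divides the numerator of $\chi_0(0)$, this excludes $k = 1$ for large $N$. The number $\chi_0(0)$ is determined up to sign by $\chi_1$, and the other coefficients of $\chi_0$ are bounded elements of $N^{-1} \Z$. There are therefore $O(N^{k-2}) = O(N^{n-3})$ polynomials $\chi$. It remains to show that each contributes at most $N^{n-1+o(1)}$.

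Let $M = \GL_k \times \GL_j$, and let $P = MU$ be the upper block triangular subgroup. By primary decomposition, the contribution of $\chi$ is
\[
\int_{M(\Q) \backslash G(\A)^1} \one_{\Omega_\tau}(x) \sum_{\gamma = (\gamma_0, \gamma_1)} \Phi(x^{-1} \gamma x) \, dx,
\]
where $\gamma \in M(\Q)$ and $\gamma_i$ has characteristic polynomial $\chi_i$. Use Iwasawa coordinates $x = m u k'$ with $m = (m_0, m_1)$, and let $V_1 = 0 \oplus \Q^j$. The lattice $L_x \cap V_1$ is isometric to $L_{m_1}$.

Suppose that the integrand is non-zero. Then all successive minima of $L_x$ lie between $N^{-O(1)}$ and $N^{O(1)}$. The map $N^{k+1} \chi_0(\gamma)$ preserves $L_x$, has norm $N^{O(1)}$ and maps $\Q^n$ onto $V_1$. Hence the successive minima of $L_{m_1}$ also lie between $N^{-O(1)}$ and $N^{O(1)}$. It follows that $\log |\det m_1|_\A \ll \log N$, and that $m_1$ lies, up to a positive scalar, in the truncated domain $\Omega_{\tau'}$ of $\GL_j$ for some $\tau' \ll \log N$. We keep only these two conditions in place of $x \in \Omega_\tau$.

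Put $\gamma' = m^{-1} \gamma m$. The map $u \mapsto \gamma'^{-1} u^{-1} \gamma' u$ is a linear automorphism of $U(\A)$. Its determinant lies in $\Q^\times$, because $\chi_0$ and $\chi_1$ are coprime, so it preserves the measure. The integral over $u$ is thus the constant term of $\Phi$ along $P$, evaluated at $\gamma'$.

Let $N_1 \ll 1$ be the denominator of $\chi_1(0)$. In \eqref{eq-satake}, the determinants of $\gamma_0$ and $\gamma_1$ select one term at each prime dividing $pN$. The constant term is therefore
\[
\ll (pN)^{j/2} \, \Phi'(m_0^{-1} \gamma_0 m_0) \, F_1(m_1^{-1} \gamma_1 m_1).
\]
Here $\Phi'$ is the function $\Phi$ for $\GL_k$ and level $N/N_1$, with a fixed non-negative archimedean component, and $F_1 \geq 0$ lies in a fixed finite set of test functions on $\GL_j(\A)^1$. The integral over $m_0$ is at most $N^{k-1+o(1)}$ by Lemma \ref{lemma-class-number}. The integral over $\Omega_{\tau'}$ is $O((\log N)^{j-1})$ by \eqref{eq-truncation} for $\GL_j$. The remaining central variable contributes $O(\log N)$. The total is at most $N^{j + k - 1 + o(1)}$, as required.
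\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-elliptic}]
By \eqref{eq-phi0} and Lemma \ref{lemma-reciprocity}, $\Phi_0$ has the same kernels as $N^{-1} \sum_{d \leq N} \Phi^{(d)}$. This function is bi-$G(\hat\Z)$-invariant, and its Sobolev norm is $N^{O(1)}$. Hence the left-hand side of \eqref{eq-truncation} is $O(1)$ for $F = \Phi_0$ and $\tau \geq C \log N$, where $C$ is a large constant.

Suppose that $\chi_\gamma$ is irreducible and $\Phi(x^{-1} \gamma x) \neq 0$. For a shortest vector $v \in L_x$, the vectors $v (N\gamma)^i$ with $0 \leq i < n$ are linearly independent. Thus $\lambda_n \ll N^{n-1} \lambda_1$, and $x \in \Omega_\tau$ if $C$ is large enough. Together with Lemma \ref{lemma-reducible}, this gives
\[
J^\tau(\Phi_0) - \sum_\chi H(\chi) \ll N^{2n-4+o(1)}, \qquad C \log N \leq \tau \leq 2C \log N.
\]
The left-hand side is a polynomial in $\tau$ of degree less than $n$. Lagrange interpolation at $n$ equally spaced points gives the same bound at $\tau = 0$.
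\end{proof}

\section{Averaging class numbers} \label{sec-average}

Fix an integer $t \ll 1$ and let $c = \pm y$. The admissible polynomials with $e_1 = t$ and $e_n = c$ are $\chi_a = (t, a/N, c)$, where $a$ runs over the points of $\Z^{n-2}$ in a box of side $O(N)$. We regard $g_\ell(a) = g_\ell(\chi_a)$ as a function on $\Z_\ell^{n-2}$.

\subsection{Large primes}

For a number field $E$, let $r_E(\ell)$ be the number of its primes of norm $\ell$. We use \cite[Theorem 1.1]{LTZ}, applied to the standard representation of $S_n$. It states that for every $\eta > 0$ there are $A, c_3 > 0$ such that all but $O_\eta(Q^\eta)$ of the fields $E$ of degree $n$ with Galois group $S_n$ and absolute discriminant at most $Q$ satisfy
\begin{equation} \label{eq-ltz}
\sum_{\ell \leq x} (r_E(\ell) - 1) \ll_\eta x \exp(-c_3 \sqrt{\log x}) \qquad \text{for all } x \geq (\log Q)^A.
\end{equation}

\begin{lemma} \label{lemma-tail}
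Let $Y = (\log N)^{B}$ with $B \geq 2$ a large constant. For all but $O(N^{n-9/4} \log N)$ values of $a$, the polynomial $\chi_a$ is irreducible and $\prod_{\ell > Y} g_\ell(a) = 1 + o(1)$, uniformly in $a$.
\end{lemma}

\begin{proof}
Suppose that, for each prime $\ell \leq \sqrt N$ not dividing $pN$, one square-free factorisation type is forbidden for $\chi_a$ modulo $\ell$. By Lemma \ref{lemma-types}, this excludes a proportion $\gg 1$ of the classes of $a$ modulo each large $\ell$. By the large sieve in $n-2$ variables \cite{Gal}, at most $O(N^{n-5/2} \log N)$ values of $a$ remain.

A proper subgroup of $S_n$ misses some conjugacy class. This bound therefore applies to the $a$ for which $\chi_a$ is inseparable or has Galois group different from $S_n$. It also applies to the $a$ for which $\Q[Z]/(\chi_a)$ is a given field $E$, because the splitting of $\ell$ in $E$ allows at most one type.

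The fields that occur have discriminant at most $Q = N^{O(1)}$. Choose $\eta$ so that at most $O(N^{1/4})$ of them violate \eqref{eq-ltz}, and discard the corresponding $a$. For the remaining $a$, Lemma \ref{lemma-density} gives
\[
\sum_{\ell > Y} \log g_\ell(a) = \sum_{\ell > Y} \frac{r_E(\ell) - 1}{\ell} + O\Bigl( \frac{\log N}{Y} \Bigr),
\]
since only $O(\log N)$ primes divide $N \disc(N\chi_a)$. This is $o(1)$ by \eqref{eq-ltz} and partial summation.
\end{proof}

\subsection{Small primes}

\begin{lemma} \label{lemma-mean}
The average of $\prod_{\ell \leq Y} g_\ell(a)$ over the integer points of a box with sides $\asymp N$ is $(1 + o(1)) \, \kappa(N) \, \fS(t,c)$.
\end{lemma}

\begin{proof}
We first compute the local means, noting that $Y < p$. For $\ell \nmid pN$ we have $\int g_\ell = s_\ell(t,c)$ by \eqref{eq-s-ell}. Let $q \mid N$. The set $\cT_q^0$ has $dX$-measure $q^n \vol(\cT_q^0) \prod_{j=1}^n \zeta_q(j)^{-1}$, and $\Z_q \times q^{-1} \Z_q^\times$ has measure $q - 1$. By Lemma \ref{lemma-uniform},
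\[
\zeta_q(2) \cdots \zeta_q(n) \int_{(q^{-1} \Z_q)^{n-2}} \nu_q\bigl(\one_{\cT_q}, (t,e,c)\bigr) \, de = q^{n-1} \vol \cT_q^0.
\]
By \eqref{eq-invert}, the left-hand side is $q^{n-1} q^{n-2} \int g_q$. Hence $\int g_q = \kappa(q)$ by \eqref{eq-volumes}. Since $N$ has $O(\log N) = o(Y)$ prime factors, we obtain
\[
\prod_{\ell \leq Y} \int g_\ell = (1 + o(1)) \, \kappa(N) \, \fS(t,c) \gg 1.
\]

Next, $g_\ell$ is constant on all but a proportion $O(1/\ell)$ of the residue classes modulo $\ell$. For $\ell \nmid N$, this follows from Lemmas \ref{lemma-density} and \ref{lemma-types}. For $q \mid N$, we have $\chi_a^\ast \equiv Z^2 R(Z) \pmod q$, where $R$ runs over all monic polynomials of degree $n-2$. Suppose that $R$ is square-free and $R(0) \neq 0$. The quadratic factor of $\chi_a^\ast$ that lifts $Z^2$ is then an Eisenstein polynomial. The order $\Z_q[Z]/(\chi_a^\ast)$ is thus maximal, and $g_q(a)$ depends only on $R$.

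Fix large integers $z$ and $m$. Let $g_\ell^+$ and $g_\ell^-$ be the supremum and infimum of $g_\ell$ over residue classes modulo $\ell^m$ if $\ell \leq z$, and modulo $\ell$ if $\ell > z$. For $\ell > z$, the last paragraph gives $\int g_\ell^\pm = (1 + O(\ell^{-2})) \int g_\ell$. For $\ell \leq z$, the function $\nu_\ell$ is uniformly continuous and bounded below. Hence $\int g_\ell^\pm / \int g_\ell \to 1$ as $m \to \infty$, uniformly in $N$, $p$ and $t$. It thus suffices to show, for fixed $z$ and $m$, that the average of $\prod_{\ell \leq Y} g_\ell^\pm$ is $\prod_{\ell \leq Y} \int g_\ell^\pm + o(1)$.

Expand $\prod_{z < \ell \leq Y} g_\ell^\pm = \sum_d u_d$, where $d$ is square-free and $u_d = \prod_{\ell \mid d} (g_\ell^\pm - 1)$. The function $u_d$ has period $d$, and $|u_d| \leq \prod_{\ell \mid d} (C/\ell)$ for some constant $C$. By Rankin's trick, the terms with $d > \sqrt N$ are bounded in total by
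\[
N^{-1/(2 \log Y)} \prod_{\ell \leq Y} (1 + 3C/\ell) = o(1).
\]
For $d \leq \sqrt N$, the average of $u_d \prod_{\ell \leq z} g_\ell^\pm$ over the box differs from its mean over a period by $O_{z,m}(N^{-1+o(1)})$. The mean over a period factors by the Chinese remainder theorem. Summing over $d$ completes the proof.
\end{proof}

\begin{proposition} \label{prop-average}
We have
\[
\sum_{\chi_a \textup{ irreducible}} H(\chi_a) = \kappa(N) N^{2n-3} \bigl( y^{n-1-1/n} \, w_\pm(t y^{-1/n}) \, \fS(t, \pm y) + o(1) \bigr).
\]
\end{proposition}

\begin{proof}
The product $\prod_{\ell \leq Y} g_\ell$ is always at most $N^{o(1)}$, and so is $\prod_\ell g_\ell$ for irreducible $\chi_a$. By Lemmas \ref{lemma-class-number}, \ref{lemma-tail} and \ref{lemma-mean}, the sum equals
\[
N^{n-1} \sum_a \nu_\infty(t, a/N, c) \prod_{\ell \leq Y} g_\ell(a) + o\bigl(\kappa(N) N^{2n-3}\bigr).
\]
By compactness, it suffices to argue along a sequence on which $c$ tends to some $c_0$. The function $\nu_\infty(t, e, c)$ is bounded, and it is supported in a fixed box in the variable $e$. It is continuous at $(t, e, c_0)$ for all $e$ outside a closed null set. Given $\eta > 0$, we can therefore cut the box into finitely many smaller ones so that, for large $N$, the function varies by at most $\eta$ on each of them, apart from boxes of total volume at most $\eta$. Apply Lemma \ref{lemma-mean} to each box, dilated by $N$, and use that $g_\ell \geq 0$. Letting $\eta \to 0$, we conclude by \eqref{eq-s-infty}.
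\end{proof}

\section{Final steps}

\begin{proof}[Proof of Theorem \ref{thm-trivial}]
We sum Proposition \ref{prop-average} over both signs and the $O(1)$ values of $t$, and we apply Proposition \ref{prop-elliptic}. By \eqref{eq-phi0},
\begin{align*}
\sqrt p \, J(f \otimes T_p \otimes U_N) &= N^{2-n} y^{1 - n/2} J(\Phi_0) \\
&= \kappa(N) N^{n-1} \Bigl( y^{n/2 - 1/n} \sum_\pm \sum_t w_\pm(t y^{-1/n}) \, \fS(t, \pm y) + o(1) \Bigr).
\end{align*}
Since $\theta < 1/2$, the theorem follows from the first formula of Proposition \ref{prop-spectral}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-average}]
We have $\kappa(N) \to 1$. By \eqref{eq-s-ell}, the product $\fS$ converges uniformly and its factors are continuous in $c$. For fixed $z$, the numbers $p/N$ equidistribute in $I \times \prod_{\ell \leq z} \Z_\ell^\times$, by the prime number theorem in arithmetic progressions. We may thus replace $s_\ell(t, c)$ by its mean over $c \in \Z_\ell^\times$. This mean is the density at $t$ of the trace on $\GL_n(\Z_\ell)$, and it depends only on $t$ modulo $\ell$.

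For a non-trivial additive character $\varphi$ of $\F_\ell$, consider the sum of $\varphi(\tr g)$ over $\GL_n(\F_\ell)$. The sum over a coset of the upper unipotent subgroup vanishes unless the coset consists of upper triangular matrices. The total is therefore $(-1)^n \ell^{n(n-1)/2}$, and the mean of $\varphi(\tr g)$ is $\prod_{j=1}^n (1 - \ell^j)^{-1}$. Fourier inversion gives the stated Euler factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-all}]
Let $T_N^\ast = N^{-(n-1)/2} \one_{\cT_N}$ be the adjoint of $T_N$. Lemma \ref{lemma-reciprocity} with $d = 1$ gives
\[
J(f \otimes T_p \otimes W_N) = \frac{N-1}{\sqrt N} \, J(f_1 \otimes T_p \otimes T_N^\ast).
\]
We expand the right-hand side spectrally. Only representations of level $1$ occur, and the two Hecke operators act on their $G(\hat\Z)$-fixed vectors by scalars. The Sobolev norms of $f_1$ are bounded for $y \in I$. By (S1), applied to $f_1 \otimes \one_{G(\hat\Z)}$, and by \eqref{eq-hecke},
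\[
J(f_1 \otimes T_p \otimes T_N^\ast) = (pN)^{(n-1)/2} \bigl( \hat f(y^{1/n}) + O(1/N) \bigr) + O\bigl( N^{\max(2\theta, n-2)} \bigr).
\]
The first term comes from the trivial representation. Multiplying by $\sqrt p \, (N-1)/\sqrt N$, we find
\[
\sqrt p \, J(f \otimes T_p \otimes W_N) = N^n y^{n/2} \hat f(y^{1/n}) + O\bigl(N^{n - 1/2 + \theta}\bigr).
\]
The second formula of Proposition \ref{prop-spectral} now gives the theorem, as $\frac12 - \theta = \frac{1}{n^2+1}$.
\end{proof}

\end{document}
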